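\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Spec}{\operatorname{Spec}}
\newenvironment{pf}{\par\noindent{\it Proof:} }{\hfill$\Box$\par\medskip}

\begin{document}
\title{The complexity of the theories of $p$-adic fields, residue rings and finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{DM} D'Aquino and Macintyre analyzed residue rings at prime powers by viewing them as truncations of Henselian valuation rings. Here we determine which of the classical decidable theories of Ax, Kochen and Ershov are elementary recursive. The theory of $\Q_p$ is polynomial-time equivalent to Presburger Arithmetic. The theories of all $\F_p$, of all $\Q_p$, and of all $\Z/m\Z$ are elementary. The theory of all finite fields is not: it is complete for the class {\sc Tower}.
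\end{abstract}

\section{Introduction}

\subsection{}
The decidability theorems of Ax, Kochen and Ershov \cite{Ax68,AK,Er} leave the following question.

\medskip
Are the theory of $\Q_p$ and the theory of finite fields elementary, that is, decidable in time bounded by a tower of exponentials of fixed height?
\medskip

Primitive recursive procedures were given by Cohen \cite{Co} for $\Q_p$, and by Fried and Sacerdote \cite{FS} for finite fields. The complexity of the theory of finite fields is one of the open problems of Compton and Henson \cite[\S10]{CH}. For $\Q_p$, Egidi announced a doubly exponential space bound in \cite{E1}, but her later analysis \cite{E2} argues against the expectation that cylindrical decomposition gives any elementary bound. Elementary bounds are known for linear formulas \cite{We}, and for the exceptional primes in the Ax--Kochen transfer principle \cite{Br}. We know of no earlier answer for either full theory.

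The answer is yes for $\Q_p$ and no for finite fields.

Our treatment of $\Q_p$ has a parallel in the method of \cite{DM}. There one lifts a residue ring to a Henselian valuation ring, separates the problem into a residue part and a Presburger part, and truncates again. Here a sentence about $\Q_p$ is turned into a game played in a truncation $\Z/p^N\Z$ and a bounded segment of the value group. Bounds for that game then come back down to the residue rings.

\subsection{}
Write $\exp_r(n)$ for a tower of $r$ twos with $n$ on top. Let $\mathsf B$ be the class of problems decided by alternating machines in time $\exp_2(n^{O(1)})$ with $n^{O(1)}$ alternations. It is contained in doubly exponential space, and Presburger Arithmetic is $\mathsf B$-complete under polynomial-time reductions \cite{Be}. {\sc Tower} consists of the problems decidable in time bounded by a tower of elementary height. Problems hard for it under elementary reductions are not elementary \cite{Sc}. The results come in three stages.

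\medskip\noindent{\bf Stage 1.} One prime. For each $p$ the theory of $\Q_p$ is $\mathsf B$-complete (Theorem \ref{Qp}).

\medskip\noindent{\bf Stage 2.} All primes and all moduli. The theories of the classes of all $\F_p$, all $\Q_p$, all $\Z/p^k\Z$ and all $\Z/m\Z$ are elementary (Theorems \ref{prime} and \ref{all}). Decidability of the last was a problem of Ax, solved in \cite{DeM}. Under the Generalized Riemann Hypothesis (GRH) the theory of all $\F_p$ is $\mathsf B$-complete. Nothing else depends on GRH.

\medskip\noindent{\bf Stage 3.} All finite fields. Their theory is {\sc Tower}-complete (Theorems \ref{lower} and \ref{upper}). The lower bound holds in each fixed positive characteristic, and also for the field $\F_p((t))$.

\subsection{}
A {\it family of size $n$} is a set $\QQ$ of at most $n$ polynomials in $\Z[x_1,\dots,x_n]$, with degrees at most $n$ and coefficients bounded by $2^n$. The {\it $\QQ$-formulas of level $n$} are the Boolean combinations of equations $P=0$ with $P\in\QQ$. Over a valued field we also allow $v(P)\le v(P')$. The $\QQ$-formulas of level $m-1$ are the Boolean combinations of formulas $\exists x_m\psi$ with $\psi$ of level $m$. Those of level $0$ are the {\it $\QQ$-sentences}.

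There are finitely many $\QQ$-formulas up to logical equivalence. A sentence of length $n$, put in prenex form, is a $\QQ$-sentence for a family of size $O(n)$. It will matter that our bounds depend only on $\QQ$.

\section{Algebraic properties of approximations}

Let $v$ be the valuation on $\Q_p^{alg}$ with $v(p)=1$. For $\nu>0$ write $a\approx_\nu s$ if $v(a-s)\ge v(s)+\nu$. This is an equivalence relation, and the class of $0$ is $\{0\}$.

Fix a finite family $(f_j)_{j\in I}$ in $\Q_p[y]$, of degrees at most $d$ and not all constant. Fix also targets $s_j\in\Q_p$ and a rational $\nu>0$. We study the system
\begin{equation}\label{sys}
f_j(y)\approx_\nu s_j\qquad(j\in I).
\end{equation}

\subsection{Solutions in $\Q_p$}
We combine a $p$-adic form of Thom's Lemma, in the spirit of \cite{Co}, with the following result of Ax \cite{Ax70}. If $v(c'-c)\ge r$ for all conjugates $c'$ of $c\in\Q_p^{alg}$, then $v(b-c)\ge r-p/(p-1)^2$ for some $b\in\Q_p$.

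\begin{lemma}\label{descent}
Suppose the family is closed under differentiation, and $\nu'=\nu-4/(p-1)>0$. If \eqref{sys} has a solution in $\Q_p^{alg}$, then the system with $\nu'$ in place of $\nu$ has a solution in $\Q_p$.
\end{lemma}

\begin{pf}
Put $\rho=1/(p-1)$ and $\mu=\nu-\rho$, and recall that $v(l!)\le(l-1)\rho$ for $l\geq 1$. Let $c\notin\Q_p$ be a solution, and let $c+\delta$ be a conjugate with $v(\delta)$ least. It is also a solution.

For a nonzero $f$ in the family, let $i$ be the largest index minimizing $v(f^{(i)}(c))+i(v(\delta)-\mu)$. Suppose $i\ge1$, and put $g=f^{(i-1)}$. In
\[
g(c+\delta)-g(c)=\sum_{l\ge1}f^{(i-1+l)}(c)\,\delta^l/l!
\]
the first term has strictly smaller value than the others, since $\mu\ge\rho$. That value is finite and at most $v(g(c))+\mu$. This contradicts $g(c+\delta)\approx_\nu g(c)$. So $i=0$, and
\[
v(f^{(l)}(c))+l\,v(\delta)>v(f(c))+l\mu\qquad(l\ge1).
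\]
Take $b\in\Q_p$ with $v(b-c)\ge v(\delta)-2\rho$. The $l$-th term in the Taylor expansion of $f(b)$ at $c$ has value at least $v(f(c))+l(\mu-3\rho)$. Hence $f(b)\approx_{\nu'}f(c)$.
\end{pf}

\subsection{Solutions in $\Q_p^{alg}$}
We test solvability by a computation in $\Z/p^N\Z$, where $N>2d\nu$ is an integer. Only about $\log d$ polynomials are examined at a time. The same economy is familiar from sign determination over the reals, see \cite[Ch.~10]{BPR}.

Let $h$ be least with $2^h>d$. For $f_i$ nonconstant and $J\subseteq I$ with $|J|\le h$, put
\[
R_{iJ}(W,T,U)=\operatorname{Res}_y\Big(f_i-W,\ T-\sum_{j\in J}U_jf_j\Big),
\]
the Sylvester determinant for the degrees $\deg f_i$ and $d$. It is nonzero, has degree at most $d$ in $W$, and is homogeneous of degree $\deg f_i$ in $(T,U)$. Put $(t_j,\epsilon_j)=(s_j,1)$ if $s_j\ne0$, and $(t_j,\epsilon_j)=(p^z,0)$ otherwise, where $z$ is a large integer.

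\medskip\noindent{\bf The test.}
\begin{enumerate}
\item Multiply $R_{iJ}(t_iW,T,(U_j/t_j)_j)$ by the power of $p$ which makes the least value of a coefficient $0$, and reduce modulo $p^N$. For large $z$ the result is independent of $z$, since only terms with the least exponent of $p^z$ can survive.
\item Substitute $W+\epsilon_i$ for $W$ and $T+\sum_{j\in J}\epsilon_jU_j$ for $T$. Give a nonzero term $rW^aT^bU^e$ the weight $v(r)+\nu(a+b)$. Let $n_{iJ}$ be the largest $b$ in a term of least weight.
\item Accept if, for some $i$, there is a list of $\deg f_i$ subsets of $I$, one of them equal to $I$, such that each $J$ with $|J|\le h$ is contained in exactly $n_{iJ}$ members of the list.
\end{enumerate}

\begin{prop}\label{test}
The test accepts if and only if \eqref{sys} has a solution in $\Q_p^{alg}$.
\end{prop}

\begin{pf}
Put $g_j=(f_j-s_j)/t_j$, and let $X_z$ be the set of $c$ with $v(g_j(c))\ge\nu$ for all $j$. These closed sets decrease with $z$, and their intersection is the solution set of \eqref{sys}. If $s_j=0$ for some nonzero $f_j$, then points of $X_z$ approach the finite set of roots of $f_j$ as $z$ grows. Otherwise $X_z$ does not depend on $z$. So \eqref{sys} is solvable exactly when $X_z\neq\emptyset$ for all large $z$.

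Adjoin a transcendental $w$, with the Gauss valuation for which $v(w)=\nu$, and extend $v$ to the algebraic closure. For nonconstant $g_i$, the condition $v(g_i)\ge\nu$ defines a finite union of balls. Each contains a root of $g_i$ and a root of $g_i-w$. Balls are nested or disjoint, so a nonempty intersection of such unions contains one of the balls. Let $c_1,\dots,c_{\deg f_i}$ be the roots of $g_i-w$, and put
\[
B_{il}=\{j\in I:v(g_j(c_l))\ge\nu\}.
\]
Then $X_z\ne\emptyset$ if and only if some $B_{il}$ equals $I$.

Carry out steps 1 and 2 without reducing modulo $p^N$, and set $W=w$. The result is a constant multiple of
\[
\prod_l\Big(T-\sum_{j\in J}U_jg_j(c_l)\Big).
\]
The part of least weight is multiplicative, and in the $l$-th factor it involves $T$ exactly when $J\subseteq B_{il}$. The substitution in step 2 is invertible over $\Z$, so some coefficient is still a unit. The least weight is therefore at most $2d\nu<N$, and reduction modulo $p^N$ loses no term of least weight. Thus $n_{iJ}$ is the number of $l$ with $J\subseteq B_{il}$.

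It remains to see that these numbers determine the list $(B_{il})_l$ up to order. Given two different lists with the same numbers, subtract their multiplicity functions. We get a nonzero function on $\{0,1\}^I$, supported on at most $2d$ points, and orthogonal to all polynomials of degree at most $h$. Choose a coordinate which splits the support, keep the smaller part, and repeat. After at most $h$ steps one point remains. The indicator function of the conditions imposed has degree at most $h$, and this contradicts orthogonality.
\end{pf}

\noindent{\bf Remark 1.} The test needs the degrees of the $f_j$, and needs the $s_j$ and the coefficients of the $R_{iJ}$ only up to $\approx_N$. Their values enter only in step 1, through the signs of expressions $\lambda+c$. Here $|c|\le N$, and $\lambda$ is an integral linear form in at most $h+3$ of the values, with coefficients bounded by $2d$.

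\section{Truncations}

Let $\QQ$ have size $n$. We define finite sets $\PP_m\subseteq\Z[x_1,\dots,x_m]$ downwards, starting with $\PP_n\supseteq\QQ$. For $m\ge1$ we put $x_m$ in $\PP_m$ and close under $\partial/\partial x_m$. Let $d_m$ be the largest degree in $\PP_m$, and regard its members as polynomials in $y=x_m$. In $\PP_{m-1}$ we put their coefficients. We also put in the coefficients of all the $R_{iJ}$, formed with the bound $d_m$ and with every possible value of $\deg f_i$.

We have $d_{m-1}\le2d_m^2$, so all degrees are bounded by some $d=\exp_2(O(n))$ with $d\geq 2$. At each step the bit length of the coefficients is multiplied by at most $d^{O(1)}$, and
\[
\log|\PP_{m-1}|\le O(\log d)\,(\log|\PP_m|+\log d).
\]
So the $\PP_m$ can be written down in time $\exp_2(O(n^2))$. Choose precisions
\begin{equation}\label{prec}
N_n=1,\qquad \nu_m=N_m+4,\qquad N_{m-1}=2d_m\nu_m+1 .
\end{equation}
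Then $N_0\leq\exp_2(O(n))$.

A {\it state of level $m$} is a family $s=(s_P)_{P\in\PP_m}$ whose entries are $0$ or of the form $up^\gamma$, with $0<u<p^{N_0}$, $p\nmid u$ and $\gamma\in\Z$. The {\it exponents} $\gamma$ are written in binary. The state {\it describes} $a\in\Q_p^m$ if $P(a)\approx_{N_m}s_P$ for all $P\in\PP_m$. Truncating the integers in $\PP_0$ to $N_0$ significant digits gives a state describing the empty tuple.

Let $s$ describe $a\in\Q_p^{m-1}$. By Remark 1, $s$ supplies what the test needs to know about the $P(a,y)$, $P\in\PP_m$, for $N=N_{m-1}$ and $\nu=\nu_m$. Call a state $s'$ of level $m$ a {\it successor} of $s$ if the test accepts the targets $s'$. This depends only on $s$ and $s'$.

\begin{lemma}\label{succ}
Let $s$ describe $a$. Every successor of $s$ describes $(a,b)$ for some $b\in\Q_p$, and every $(a,b)$ is described by a successor of $s$.
\end{lemma}

\begin{pf}
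The first claim follows from Proposition \ref{test} and Lemma \ref{descent}. For the second, truncate the $P(a,b)$ to $N_0$ significant digits and apply Proposition \ref{test}.
\end{pf}

Next we truncate the value group. A successor has very many exponents, but only one degree of freedom.

\begin{lemma}\label{rank}
Let $s$ describe a tuple and let $s'$ be a successor. There is an integer $j$ such that every exponent $\beta$ of $s'$ satisfies a relation
\begin{equation}\label{rel}
e\beta=e'j+\gamma_1-\gamma_2,\qquad 1\le e\le d,\quad |e'|\le d,
\end{equation}
where each of $\gamma_1,\gamma_2$ is $0$ or an exponent of $s$.
\end{lemma}

\begin{pf}
Let $s$ describe $a$ and $s'$ describe $(a,b)$, and write $f_l$ for the polynomials $P(a,y)$. If every exponent satisfies such a relation with $e'=0$, take $j=0$. Otherwise let $j=v(f_i(b))$ be one which does not. Then $f_i$ is nonconstant, and
\[
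R_{i\{l\}}(f_i(b),f_l(b),1)=0
\]
for each $l$. If $f_l(b)\ne0$, two nonzero terms of this sum have the same value. This gives a relation of the required shape for $\beta=v(f_l(b))$, with $(e,e')\ne(0,0)$. By the choice of $j$ we have $e\ne0$.
\end{pf}

We can now argue as Ferrante and Rackoff do for Presburger Arithmetic \cite{FR}. A {\it $w$-form} is an integral linear form with at most $w$ nonzero coefficients, each bounded by $2^w$. For integer tuples write $\gamma\sim_{w,M}\tilde\gamma$ if $\gamma\equiv\tilde\gamma\pmod M$, and $\lambda(\gamma)+c$ and $\lambda(\tilde\gamma)+c$ have the same sign for all $w$-forms $\lambda$ and integers $|c|\le M$. Given parameters $w_m,M_m$, two states of level $m$ are {\it similar} if they have the same zero entries and the same units $u$, and their exponents are related by $\sim_{w_m,M_m}$.

\begin{lemma}\label{similar}
The parameters can be chosen so that the following holds. Let $s,\tilde s$ be similar states of level $m-1$, each describing a tuple. Then every successor $s'$ of $s$ is similar to a successor of $\tilde s$ whose exponents are at most $\exp_2(O(n^2))$ bits longer than the longest exponent of $\tilde s$.
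\end{lemma}

\begin{pf}
Start with $w_n=\lceil\log_2d\rceil+4$ and $M_n=N_0$. For a large absolute constant $C$ put
\[
w=Cw_m\lceil\log_2d\rceil,\qquad M=d!\,d^{w_m}M_m,
\]
\[
w_{m-1}=2w+1,\qquad M_{m-1}=(2^{2w+2})!\,M.
\]
Then $w_0\le2^{O(n^2)}$ and $\log M_0\le\exp_2(O(n^2))$. Let $\gamma,\tilde\gamma,\gamma'$ be the exponents of $s,\tilde s,s'$, and take $j$ from Lemma \ref{rank}.

Consider the rationals $r=(\lambda(\gamma)+c)/e$, where $\lambda$ is a $w$-form, $|c|\le M$ and $1\le e\le2^w$. Let $\tilde r$ be the corresponding numbers for $\tilde\gamma$. By similarity $r-\tilde r\in M\Z$, and the correspondence preserves the signs of $r_1-r_2$ and $r_1-r_2-M$. So the two sets are ordered alike, and corresponding gaps are either of equal length or both longer than $M$. We can therefore choose $\tilde j\equiv j\pmod M$ in the position corresponding to that of $j$, with $|\tilde j|\le w2^w\max|\tilde\gamma|+2M$. Then $(\gamma,j)\sim_{w,M}(\tilde\gamma,\tilde j)$.

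Define $\tilde\gamma'$ from $(\tilde\gamma,\tilde j)$ by the relations \eqref{rel}. Since $d!M_m$ divides $M$, it is integral and congruent to $\gamma'$ modulo $M_m$. A $w_m$-form in $(\gamma,\gamma')$ becomes a $w$-form in $(\gamma,j)$ after clearing a denominator of size at most $d^{w_m}$. Hence $(\gamma,\gamma')\sim_{w_m,M_m}(\tilde\gamma,\tilde\gamma')$. By Remark 1, the state with exponents $\tilde\gamma'$ and the zeros and units of $s'$ is a successor of $\tilde s$.
\end{pf}

\begin{thm}\label{Qp}
Given a prime $p$ and a sentence of length $n$, an alternating machine decides whether it holds in $\Q_p$ in time $\exp_2(O(n^2))(\log p)^{O(1)}$, with $O(n)$ alternations. For each $p$ the theory of $\Q_p$ is $\mathsf B$-complete.
\end{thm}

\begin{pf}
Tuples described by similar states of level $m$ satisfy the same $\QQ$-formulas of level $m$. This is clear for $m=n$, and follows downwards from Lemmas \ref{succ} and \ref{similar}.

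Now take $\tilde s=s$ in Lemma \ref{similar}. We see that the quantifier on $x_m$ may be replaced by a quantifier over those successors whose exponents have at most $m\exp_2(O(n^2))$ bits. The machine chooses these states in turn, existentially or universally, and evaluates the matrix on the last one. Steps 1 and 2 of each test are deterministic, and step 3 costs one further guess. All of this fits in the stated time.

Hardness holds because the value group interprets Presburger Arithmetic.
\end{pf}

As in \cite{DM}, we return to residue rings through $\Z/p^k\Z\cong\Z_p/\alpha\Z_p$, where $v(\alpha)=k$. Given a $\QQ$-sentence $\varphi$ about rings, relativize its quantifiers to $v(x)\ge0$, replace $P=0$ by $v(\alpha)\le v(P)$, and quantify existentially over $\alpha$ with $0<v(\alpha)<\infty$. This gives a $\QQ^+$-sentence $\varphi^+$, where $\QQ^+$ has size $O(n)$ and depends only on $\QQ$. It holds in $\Q_p$ exactly when $\varphi$ holds in some $\Z/p^k\Z$. Since $v(\alpha)$ is an exponent of a state of level $1$, we get the following.

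\begin{cor}\label{smallk}
If a $\QQ$-sentence holds in $\Z/p^k\Z$ for some $k\geq1$, then it does so, with the same $p$, for some $k\le\exp_3(O(n^2))$.
\end{cor}

\section{Varying the prime}

\subsection{}
We first treat residue fields, by the Galois stratification of \cite{FS}. In that procedure each new stratification depends on the covers already built. In large characteristic we can avoid this dependence. All the strata will be fixed in advance by a projection like that of Collins \cite{Col}, and only the covers will grow.

The reason is the following standard consequence of Abhyankar's Lemma \cite[XIII 5.5 and X 1.2]{SGA}. Let $S$ be a connected regular scheme, and let $U\subseteq\mathbb P^1_S$ be the complement of a divisor finite \'etale over $S$. Let $Y\to U$ be a Galois \'etale cover whose degree is invertible on $S$. Then $Y$ is fibrewise dense in a smooth proper curve over $S$. In particular $Y\to S$ factors canonically through a finite \'etale $S$-scheme, whose geometric fibres are the sets of irreducible components of the geometric fibres of $Y$.

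\begin{prop}\label{galois}
Let $\QQ$ have size $n$. There are integers $N\le q_0$ and a Galois number field $L$, unramified outside $N$, with $q_0,[L:\Q]\le\exp_3(O(n))$, such that the following holds. For $q=p^f>q_0$ with $p\nmid N$, the truth of each $\QQ$-sentence in $\F_q$ depends only on the class of ${\rm Frob}_p^f$ in ${\rm Gal}(L/\Q)$.
\end{prop}

\begin{pf}
Put $\QQ_n=\QQ$, and regard the members of $\QQ_m$ as polynomials in $y=x_m$. Let $\QQ_{m-1}$ consist of their coefficients and of the principal subresultant coefficients of the pairs $(F,\partial F/\partial y)$. Here $F$ is any product of two members of $\QQ_m$, possibly equal, with any number of leading terms deleted.

The number of polynomials, their degrees and their bit lengths grow polynomially at each step, so they are at most $\exp_2(O(n))$. Let $D=\exp_2(O(n))$ exceed twice the sum of the degrees in each $\QQ_m$. Let $N$ be $D!$ times the absolute value of the product of the nonzero integers in $\QQ_0$.

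\smallskip
{\it The cells.} We partition $\mathbb A^m_{\Z[1/N]}$ into cells $S=\Spec A$, where $A$ is a domain smooth over $\Z$, and each member of $\QQ_m$ is zero or a unit in $A$. Start with $\Spec\Z[1/N]$.

Over a cell $S$ of level $m-1$, each nonzero member of $\QQ_m$ has invertible leading coefficient. As $A$ is normal, their monic irreducible factors $f_1,\dots,f_r$ lie in $A[y]$. By the conditions on subresultants, a product of two nonzero members has the same number of distinct roots in every geometric fibre. So in every fibre the $f_i$ are separable and pairwise coprime. The cells above $S$ are the finite \'etale $S$-schemes $Z_i=\Spec A[y]/(f_i)$, and their complement $U$ in $\mathbb A^1_S$.

\smallskip
{\it The covers.} Working downwards, we attach to each cell $S$ a connected Galois \'etale cover $Y_S$, with group $G_S$ whose order has no prime factor above $D$. At level $n$ the covers are trivial. For $S$ of level $m-1$, put $E_{Z_i}=Y_{Z_i}$, regarded as a finite \'etale $S$-scheme. Let $E_U$ be the scheme of components of the fibres of $Y_U\to S$, as above. Let $Y_S$ be the least Galois cover splitting all of these.

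The cover $E_U\to S$ is Galois with group a quotient of $G_U$. The Galois closure of $E_{Z_i}\to S$ has its group inside the wreath product $G_{Z_i}\wr{\rm Sym}(\deg f_i)$. So if $g_m$ is the largest group order at level $m$, then $g_{m-1}\le g_m^{D+1}D!$. Hence all the orders are bounded by some $g\le\exp_3(O(n))$. Put $q_0=\max(N,(4gD)^2)$.

\smallskip
{\it The induction.} We claim that for each $\QQ$-formula $\psi$ of level $m$ and each cell $S$ of that level, there is a union $C_S$ of conjugacy classes of $G_S$ with the following property. For $q$ as in the statement and $a\in S(\F_q)$, the formula $\psi(a)$ holds exactly when the Frobenius class of $a$ lies in $C_S$.

Only the passage from $\psi$ to $\exists x_m\psi$ needs proof. Let $V$ be a cell above $S$, and let $\sigma$ be the $q$-th power map. There is a witness in $V$ above $a$ exactly when $\sigma\xi=c\xi$ for some $c\in C_V$ and some geometric point $\xi$ of $Y_V$ above $a$.

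In this condition we may replace $Y_V$ by $E_V$. For $V=Z_i$ they coincide. For $V=U$, a component preserved by $c^{-1}\sigma$ gives, by twisting, an absolutely irreducible curve over $\F_q$. Its genus is at most $gD/2$ by the tame Hurwitz formula, and it omits at most $g(D+1)$ points of its smooth completion. By Weil's theorem it has a rational point. The converse is immediate.

The condition on $E_V$ depends only on the Frobenius class of $a$ in $G_S$. This proves the claim, and level $0$ gives the field $L$.
\end{pf}

We need small primes in a given class. In a Galois number field of discriminant $\mathfrak d\neq1$, every conjugacy class is the Frobenius class of an unramified prime at most $|\mathfrak d|^{O(1)}$ \cite{LMO}. Under GRH the bound is $O((\log|\mathfrak d|)^3)$ \cite{LO}. Apply this to $L(\sqrt M)$, where $M$ is even and squarefree, and use $\log|\mathfrak d_L|\le[L:\Q]\log(N[L:\Q])$ \cite[Prop.~6]{Se}. Every class of ${\rm Gal}(L/\Q)$ is then attained by a prime $p\nmid M$ with
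\begin{equation}\label{cheb}
\log p=O(\Delta),\qquad\text{where }\Delta=[L:\Q]\log(4MN[L:\Q]).
\end{equation}
Under GRH we can have $p=O(\Delta^3)$.

\begin{thm}\label{prime}
A sentence of length $n$ which holds in some $\F_p$ does so for some $p\le\exp_4(O(n))$, and under GRH for some $p\le\exp_3(O(n))$. The theory of the $\F_p$ is decidable in triply exponential space, and under GRH it lies in $\mathsf B$.
\end{thm}

\begin{pf}
Use Proposition \ref{galois} and \eqref{cheb}, with $M$ the product of the primes up to $q_0$, so that $\log M=O(q_0)$. To decide a sentence, choose universally a prime below the bound for its negation, and evaluate the sentence in $\F_p$.
\end{pf}

\subsection{}
For large $p$ the test of Section 2 takes place in the residue field. This gives a quantitative Ax--Kochen--Ershov principle, which should be compared with \cite{Br}. From now on, elementary means bounded by an elementary function of $n$.

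\begin{prop}\label{ake}
Let $\QQ$ have size $n$. There are an elementary $p_0$ and a family $\QQ^*$ of elementary size with the following property. For each $\QQ$-sentence $\varphi$ there is a $\QQ^*$-sentence $\varphi^*$ such that, for all $p>p_0$,
\[
\Q_p\models\varphi\iff\F_p\models\varphi^*.
\]
\end{prop}

\begin{pf}
Let $p_0$ exceed $12d+1$ and the absolute values of the integers in $\PP_0$. For $p>p_0$ replace \eqref{prec} by $N_m=1$ and $\nu_m=1/(3d)$. Lemma \ref{succ} remains true. Indeed $2d\nu_m<1$ and $\nu_m>4/(p-1)$, and in $\Q_p$ any positive precision implies precision $1$.

A state now consists of a {\it pattern}, giving its zero entries and its exponents, and a tuple $u$ of nonzero residues. The initial pattern is independent of $p$. Fix the patterns of $s$ and $s'$. The outcome of the test then depends only on which coefficients in step 2 vanish. After clearing denominators, these coefficients are integer polynomials in $u,u'$, independent of $p$, with elementary degrees and coefficients. Let $\QQ^*$ consist of all polynomials within these bounds in the residue variables of levels $1,\dots,n$, taken in that order. The bounds are taken large enough to allow substitution of the integers of $\PP_0$ at level $0$.

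We attach to each $\QQ$-formula $\psi$ and each pattern $\pi$ of its level a $\QQ^*$-formula $\psi_\pi(u)$, which holds exactly when $\psi$ holds of any tuple described by $(\pi,u)$. At level $n$ the pattern decides $\psi$. For $\exists x_m\psi$ take
\[
\bigvee_{\pi'}\exists u'\,\big((\pi',u')\text{ is a successor of }(\pi,u)\ \wedge\ \psi_{\pi'}(u')\big).
\]
This is correct by Lemma \ref{succ}. Up to logical equivalence the disjunction is finite.
\end{pf}

\begin{thm}\label{all}
The theories of the following classes are elementary:
\begin{enumerate}
\item the fields $\Q_p$, for all primes $p$;
\item the rings $\Z/p^k\Z$, for all primes $p$ and all $k\ge1$;
\item the rings $\Z/m\Z$, for all $m>1$.
\end{enumerate}
\end{thm}

\begin{pf}
{\it 1.} Apply Proposition \ref{galois} to $\QQ^*$. For $p$ above an elementary bound $q_1$, the $\QQ$-sentences true in $\Q_p$ depend only on the Frobenius class of $p$ in a field $L$ of elementary degree and discriminant. By \eqref{cheb} each class is attained by an elementary prime above $q_1$. So it suffices to apply Theorem \ref{Qp} to the primes below an elementary bound. Neither $\varphi^*$ nor $L$ has to be computed.

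\smallskip\noindent{\it 2.} Apply part 1 to $(\neg\varphi)^+$.

\smallskip\noindent{\it 3.} Take $q_1$ and $L$ as in part 1, for the family $\QQ^+$. The {\it type} of a $j$-tuple in a ring is the set of $\QQ$-formulas of level $j$ which it satisfies. Each type is expressed by a single formula. Suppose that $p'=p$, or that $p,p'>q_1$ have the same Frobenius class. By Corollary \ref{smallk}, each $\Z/p^k\Z$ has the same type of level $0$ as some $\Z/p'^{k'}\Z$ with $k'$ elementary. The type of level $0$ determines which types of the other levels occur. So there is an elementary bound $t$ on the number of types of each level occurring in all the $\Z/p^k\Z$ together.

We now use the usual game for products, see \cite{FR}. Consider $j$-tuples in two finite products of such rings. Suppose that, for each type, the numbers of factors in which the tuples have that type are equal or both at least $t^{n-j}$. Then the tuples have the same type in the products. For $j=n$ this is clear. For $j<n$, a new element on one side splits each class of factors into at most $t$ parts. On the other side we match the parts smaller than $t^{n-j-1}$ exactly, and give each remaining part at least that size.

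So, given $\Z/m\Z$, we may discard all but $t^{n+1}$ of its prime power factors without changing its type. Replace each remaining prime above $q_1$ by a prime above $q_1$ in the same class, using \eqref{cheb}. Keep the new primes distinct by multiplying $M$ by each one as it is chosen. Each choice multiplies $\log M$ by at most a fixed elementary factor, so all the primes are elementary. Finally reduce the exponents as above. Thus a $\QQ$-sentence true in some $\Z/m\Z$ is true for an elementary $m$, and exhaustive search decides the theory.
\end{pf}

\noindent{\bf Remark 2.} By \cite[Theorem 4.4]{DM}, the theory in part 2 is also that of the rings $\mathcal M/p^k\mathcal M$, for $\mathcal M$ a model of Peano Arithmetic.

\section{Finite fields and interpretability}

\subsection{Lower bounds}
We use the standard description of a computation by tables indexed by $A\times A$, where $A$ is a finite ordered set \cite{St}. For an alternating machine, an input, and a polynomial bound on alternations, it gives a second-order sentence $\theta$ of polynomial length, with only binary relation variables. On finite sets larger than the running time and the input length, $\theta$ expresses acceptance. For a deterministic machine $\theta$ is existential, and holds in no finite set unless the machine accepts.

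The coding of relations on a finite set by Artin--Schreier or power conditions goes back to Duret \cite{Du}. The additional point here is that a fixed amount of syntax exponentiates the size of a definable finite set.

\begin{thm}\label{lower}
The theories of all finite fields and of all pseudofinite fields are {\sc Tower}-hard, and remain so in each fixed characteristic $p>0$. The theory of $\F_p((t))$ is also {\sc Tower}-hard.
\end{thm}

\begin{pf}
Fix $p$. Let $K$ have characteristic $p$ and a definable additive subgroup $H$ of index $p$. For finite or pseudofinite $K$ take $H=\{y^p-y:y\in K\}$.

For $K=\F_p((t))$ take the series with constant coefficient $0$, compare \cite{Ku}. To define this subgroup, put $\Lambda(\sum y_it^i)=\sum y_{pi}t^i$. The map $\Lambda$ is definable from $t$, since $\Lambda(\sum_{i=0}^{p-1}t^iz_i^p)=z_0$. Solving coefficient by coefficient shows that the image of $\Lambda-1$ is $H$. The parameter can be quantified away, under the condition that the set it defines is a subgroup of index $p$.

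The $\F_p$-bilinear pairing $(x,y)\mapsto xy+H$ is nondegenerate. So, for finite $B\subseteq K$, linear algebra gives
\begin{equation}\label{span}
x\in{\rm span}_{\F_p}B\iff\forall y\,\big((\forall b\in B\ \ by\in H)\rightarrow xy\in H\big).
\end{equation}
With parameters $c_0,c_1,\dots$ put $A_0=\{0\}$ and
\[
A_{m+1}={\rm span}_{\F_p}\{(c_m-a)^{-1}:a\in A_m,\ a\ne c_m\}.
\]
Each $A_m$ is finite. Since $B$ occurs only once on the right of \eqref{span}, $A_m$ has a definition of length polynomial in $m$.

The rational functions $(X-a)^{-1}$ are linearly independent. Their values at $c_m$ are therefore independent over $\F_p$, except for at most $|A_m|p^{|A_m|}$ choices of $c_m$. So if $K$ is large enough we can arrange that $|A_{i+1}|=p^{|A_i|}$ for all $i<m$.

In the same way we can choose $b,c$ so that the elements $(c-a-ba')^{-1}$, for $(a,a')\in A_m^2$, are distinct and independent. Every binary relation on $A_m$ then has the form
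\[
\{(a,a'):y/(c-a-ba')\in H\}
\]
for some $y\in K$.

Now take a deterministic machine whose running time is bounded by a tower of elementary height, and an input. Choose an elementary $m$ so that $A_m$ can be larger than the running time. Relativize $\theta$ to $A_m$, replace its relation variables by codes $y$, quantify existentially over all parameters, and conjoin $p=0$. If the resulting sentence holds in any of our fields, the machine accepts. If the machine accepts, the sentence holds in all sufficiently large ones of characteristic $p$. Since {\sc Tower} is closed under complement, this proves hardness.
\end{pf}

For prime fields the usual methods, as in \cite{CH}, match Theorem \ref{prime}.

\begin{prop}
The theory of the $\F_p$ is $\mathsf B$-hard. Under GRH it is $\mathsf B$-complete.
\end{prop}

\begin{pf}
Let $e=\exp_2(m)$. The relation $y=x^e$ is the $2^m$-fold iterate of squaring. By the standard doubling construction it has a definition of length polynomial in $m$. If $p$ is odd and $-1$ is an $e$-th power, then $A=\{x:x^e=1\}$ has $e$ elements.

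For large $p$ and suitable $b$, Weil's theorem shows that every binary relation on $A$ has the form $\{(a,a'):y+a+ba'\text{ is a square}\}$. This property of $b$ is first-order: it says that the coded relations include $\emptyset$ and are closed under adding a pair.

Choose $m$ so that $e$ exceeds the running time. Take the sentence saying that these conditions on $p$ and $b$ imply the translation of $\theta$. It holds in all $\F_p$ exactly when the machine accepts.
\end{pf}

\subsection{The upper bound}

\begin{thm}\label{upper}
A sentence of length $n$ true in some finite field is true in one whose size is bounded by a tower of height $O(n)$. Hence the theory of finite fields is {\sc Tower}-complete.
\end{thm}

\begin{pf}
By Proposition \ref{galois} and \eqref{cheb} we need only consider characteristics $p\le q_0$. Fix one, put $\Omega=\F_p^{alg}$, and let $\sigma$ be the $q$-th power map. We follow the elimination of \cite{FS}, in a form where each step is visibly elementary.

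A {\it presentation of size $s$} of $\psi(x)$ consists of ring formulas $Z(x,z)$ and $\Psi(x,\bar z,\bar z')$, of length at most $s$ and interpreted in $\Omega$, with two properties. Each set $Z_a=Z(a,\Omega)$ is nonempty and has at most $s$ elements. For $q>s$, $a$ in $\F_q$, and every $s$-tuple $\bar z$ listing $Z_a$,
\[
\F_q\models\psi(a)\iff\Omega\models\Psi(a,\bar z,\sigma\bar z).
\]
Shorter lists are padded by repeating the first entry. Quantifier-free formulas have presentations with $Z_a=\{0\}$, and negation is immediate. We show that $\exists y\,\psi(x,y)$ has a presentation of size elementary in the size $s$ of one for $\psi$, uniformly in $p$.

For $r\le s$ and $\pi\in{\rm Sym}(r)$, let $W=W_{a,\pi}$ be the set of $(b,z_1,\dots,z_r)$ such that $\bar z$ lists $Z_{a,b}$ without repetition and $\Psi(a,b,\pi^i\bar z,\pi^{i+1}\bar z)$ holds for all $i$. It is constructible, has dimension at most $1$, and is stable under $\pi$. For $a$ in $\F_q$ it is also stable under $\sigma$, and $\exists y\,\psi(a,y)$ holds exactly when some $W_{a,\pi}$ has a point $w$ with $\sigma w=\pi w$.

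Quantifier elimination in algebraically closed fields has elementary bounds \cite{He}. With B\'ezout's inequality this gives a bound $\delta$, elementary in $s$, for $|\overline W\setminus W|$ and for the sum of the degrees of the components of $\overline W$. Call {\it pieces} these components, together with the points of $W$ lying on two of them. For $q$ above an elementary bound, a point $w$ as above exists if and only if $\sigma C=\pi C$ for some piece $C$. For curves $C$ this follows from Weil's theorem, applied to the normalization of the twist, which has genus at most $\delta^2$.

Points and unions of components are cut out by polynomials of degree at most $\delta$ \cite{He}, so we can quantify over them by formulas of elementary length. Among the sets cut out in that degree, $\overline W$ is the least containing $W$. Its components are the minimal $C$ such that $\overline W=C\cup C'$ for some $C'\ne\overline W$.

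For each piece, take the reduced echelon basis of the space of polynomials of degree at most $\delta$ vanishing on it. Let $Z'_a$ consist of $0$ and all coefficients of these bases, for all $r$ and $\pi$. This set has elementary size and a definition of elementary length. The action of $\sigma$ on $Z'_a$ determines its action on the pieces, by a formula of elementary length. This is the required presentation.

After $n$ steps the sentence has a presentation whose size $s$ is at most a tower of height $O(n)$. Its set $Z$ is permuted by the $p$-th power map. So for $p^f>s$ its truth in $\F_{p^f}$ depends only on $f$ modulo $s!$, and the bound follows.
\end{pf}

\medskip\noindent{\bf Concluding remarks.} The bounds in Theorem \ref{all} are elementary, but we do not claim that they are sharp. For prime fields a gap of one exponential remains without GRH, and it comes entirely from the least prime in a Chebotarev class. We say nothing about whether $\F_p((t))$ is decidable, except that no decision procedure for it can be elementary.

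\begin{thebibliography}{99}\small
\bibitem{Ax68} J. Ax, The elementary theory of finite fields, Ann. of Math. 88 (1968).
\bibitem{Ax70} J. Ax, Zeros of polynomials over local fields: the Galois action, J. Algebra 15 (1970).
\bibitem{AK} J. Ax and S. Kochen, Diophantine problems over local fields I, II, Amer. J. Math. 87 (1965).
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, Algorithms in Real Algebraic Geometry, 2nd ed., Springer, 2006.
\bibitem{Be} L. Berman, The complexity of logical theories, Theoret. Comput. Sci. 11 (1980).
\bibitem{Br} S. S. Brown, Bounds on transfer principles for algebraically closed and complete discretely valued fields, Mem. Amer. Math. Soc. 204 (1978).
\bibitem{Co} P. J. Cohen, Decision procedures for real and $p$-adic fields, Comm. Pure Appl. Math. 22 (1969).
\bibitem{Col} G. E. Collins, Quantifier elimination for real closed fields by cylindrical algebraic decomposition, Lecture Notes in Comput. Sci. 33, 1975.
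\bibitem{CH} K. J. Compton and C. W. Henson, A uniform method for proving lower bounds on the computational complexity of logical theories, Ann. Pure Appl. Logic 48 (1990).
\bibitem{DM} P. D'Aquino and A. Macintyre, The model theory of residue rings of models of Peano Arithmetic: the prime power case, arXiv:2102.00295.
\bibitem{DeM} J. Derakhshan and A. Macintyre, Decidability of the class of all the rings $\Z/m\Z$: a problem of Ax, Forum Math. Sigma 11 (2023).
\bibitem{Du} J.-L. Duret, Les corps faiblement alg\'ebriquement clos non s\'eparablement clos ont la propri\'et\'e d'ind\'ependance, Lecture Notes in Math. 834, 1980.
\bibitem{E1} L. Egidi, The complexity of the theory of $p$-adic numbers, Proc. 34th FOCS, 1993.
\bibitem{E2} L. Egidi, A quantifier elimination for the theory of $p$-adic numbers, Comput. Complexity 7 (1998).
\bibitem{Er} Yu. L. Ershov, On elementary theories of local fields, Algebra i Logika 4 (1965).
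\bibitem{FR} J. Ferrante and C. W. Rackoff, The Computational Complexity of Logical Theories, Lecture Notes in Math. 718, 1979.
\bibitem{FS} M. Fried and G. Sacerdote, Solving diophantine problems over all residue class fields of a number field and all finite fields, Ann. of Math. 104 (1976).
\bibitem{SGA} A. Grothendieck, Rev\^etements \'etales et groupe fondamental (SGA 1), Lecture Notes in Math. 224, 1971.
\bibitem{He} J. Heintz, Definability and fast quantifier elimination in algebraically closed fields, Theoret. Comput. Sci. 24 (1983).
\bibitem{Ku} F.-V. Kuhlmann, Elementary properties of power series fields over finite fields, J. Symbolic Logic 66 (2001).
\bibitem{LMO} J. C. Lagarias, H. L. Montgomery and A. M. Odlyzko, A bound for the least prime ideal in the Chebotarev density theorem, Invent. Math. 54 (1979).
\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, Effective versions of the Chebotarev density theorem, in Algebraic Number Fields, Academic Press, 1977.
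\bibitem{Sc} S. Schmitz, Complexity hierarchies beyond Elementary, ACM Trans. Comput. Theory 8 (2016).
\bibitem{Se} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, Publ. Math. IH\'ES 54 (1981).
\bibitem{St} L. J. Stockmeyer, The polynomial-time hierarchy, Theoret. Comput. Sci. 3 (1976).
\bibitem{We} V. Weispfenning, The complexity of linear problems in fields, J. Symbolic Comput. 5 (1988).
\end{thebibliography}

\end{document}
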